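\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{THM}{Theorem}[section]
\newtheorem{LEM}{Lemma}[section]
\newtheorem{CLA}{Claim}[section]
\newtheorem{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{DEF}{Definition}
\newcommand{\D}{\Delta}
\newcommand{\CC}{\mathcal C}
\newcommand{\phibar}{\overline{\varphi}}
\newcommand{\psibar}{\overline{\psi}}

\title{Edge Coloring of Multigraphs by Adding Ears}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a multigraph with maximum degree $\D(G)$ and density $\Gamma(G)$. The Goldberg--Seymour theorem states that $\max\{\D(G)+1,\Gamma(G)\}$ colors suffice for a proper edge coloring of $G$, and its algorithmic form states that such a coloring can be found in polynomial time. We give a short, self-contained proof of both. The proof grows a vertex set by two-colored ears alone, and shows that the set is elementary under every coloring that keeps the ears and two missing colors. Tashkinov trees are used only to pass from one layer of ears to the next, and are then discarded.
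\end{abstract}

\section{Introduction}

Multigraphs in this paper are finite and have no loops. A {\bf $k$-edge-coloring} of a multigraph $G=(V,E)$ gives each edge a color from $[k]=\{1,\dots,k\}$ so that edges with a common end receive different colors. The least $k$ for which one exists is the chromatic index $\chi'(G)$. It is at least the maximum degree $\D(G)$. Since each color class is a matching, it is also at least the {\bf density}
\[
\Gamma(G)=\max_{H\subseteq G,\ |V(H)|\ge2}\left\lceil\frac{|E(H)|}{\lfloor |V(H)|/2\rfloor}\right\rceil .
\]
The Goldberg--Seymour conjecture, which goes back to \cite{Gupta,Goldberg,Andersen,Seymour}, asserts that these two bounds almost determine $\chi'(G)$.

\begin{conj}\label{GS}
$\chi'(G)\le\max\{\D(G)+1,\Gamma(G)\}$ for all multigraphs $G$.
\end{conj}

Its history is described in \cite{SSTF}. Chen, Jing and Zang \cite{CJZ} gave the first proof. Hochbaum, Nishizeki and Shmoys \cite{HNS} had conjectured that the bound can be attained in polynomial time, although computing $\chi'(G)$ is NP-hard \cite{Holyer}. Algorithmic proofs were given by Jing \cite{Jing} and, in shorter form, by Chen, Hao, Yu and Zang \cite{CHYZ}; one step of the latter is disputed in \cite[Remark~2]{Jing}.

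All three proofs enlarge a Tashkinov tree \cite{Tashkinov} by alternating two operations: leaving the tree by a color that is missing nowhere in it, and closing up under the missing colors. The resulting structure depends on where each color is missing, so it is easily destroyed by a Kempe change. To control it, these proofs divide the tree into a hierarchy whose parts have their own reserved colors. The algorithmic proofs must also show that certain exit vertices do not move.

We omit the closures from the structure. What remains is a sequence $X_0\subset X_1\subset\cdots$ in which each set comes from the previous one by adding two-colored ears. The induction hypothesis concerns \emph{all} colorings that keep the ears and one missing color at each end of the uncolored edge. This has three consequences.
\begin{enumerate}
\item A new layer of ears is elementary by a direct argument: otherwise an ear can be cut in two (Lemma~\ref{LA1}).
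\item A missing color inside $X_m$ can be changed without giving up any part of $X_m$. As a result the Kempe changes we need avoid the ears altogether (Lemma~\ref{LA2}). No analysis of moving exits is required, and there is no counterpart of \cite[Lemma~4.6]{Jing}.
\item A tree never has to be closed under its reserved colors, so there is no hierarchy. The one lemma about trees (Lemma~\ref{LA3}) contains Tashkinov's theorem, which we therefore do not assume.
\end{enumerate}

Several ingredients are borrowed. Extension along ears appears in \cite{AM,Jing}, and \cite{CHYZ} adds all ears of two colors at once, one of the colors being fixed. Interchangeability and the device of reserving two colors for each connecting color are taken from \cite{CJ,CJZ,Jing}. The repeated recoloring in Lemma~\ref{LA4} is that of \cite[Lemma~4.5]{Jing}, also used in \cite{CHYZ}. The induction in Section~5 follows Kierstead \cite{Kierstead} and Tashkinov \cite{Tashkinov}. We prove everything that we use, and obtain the main theorem of \cite{Jing}.

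\begin{THM}\label{main}
There is a polynomial-time algorithm that properly colors the edges of any multigraph $G$ with at most $\max\{\D(G)+1,\Gamma(G)\}$ colors. In particular, it uses at most $\D(G)+1$ colors if $\chi'(G)\le\D(G)+1$, and exactly $\chi'(G)=\Gamma(G)$ colors otherwise.
\end{THM}

\section{Notation and terminology}

Let $k\ge\D(G)+1$, and let $e$ be an edge with ends $x,y$ such that $G-e$ is $k$-edge-colorable. Attach to each vertex $v$ exactly $k-d_{G-e}(v)$ {\bf stubs}, that is, half-edges whose only end is $v$. Every vertex has a stub, and each of $x,y$ has at least two. An {\bf element} is a stub or an edge of $G-e$. A {\bf coloring} $\psi$ assigns colors from $[k]$ to the elements so that each color occurs exactly once at each vertex. It is thus a $k$-edge-coloring of $G-e$ in which the stubs at $v$ carry the colors {\bf missing} at $v$. We write $\psibar(v)$ for the set of these colors, and $\psibar(X)=\bigcup_{v\in X}\psibar(v)$. A vertex set $X$ is {\bf elementary} if its stubs have distinct colors.

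The elements with one of two colors $\gamma,\eta$ form vertex-disjoint cycles and {\bf $(\gamma,\eta)$-paths}. Such a path is always a whole component. It begins and ends with a stub, and may consist of just two stubs at one vertex. To {\bf switch} a path is to interchange its two colors; this Kempe change gives another coloring. A path or cycle {\bf meets} $X$ if it has a vertex in $X$.

A {\bf port} of $X$ is an element with exactly one end in $X$, so it is a stub at $X$ or an edge leaving $X$. We use two facts constantly:
\begin{itemize}
\item the number of ports of $X$ of any one color has the parity of $|X|$;
\item a $(\gamma,\eta)$-path that meets $X$ contains at least two ports of $X$.
\end{itemize}
A {\bf $(\gamma,\eta)$-exit path} of $X$ is a terminal segment of a $(\gamma,\eta)$-path that starts at a vertex $s\in X$ with an edge and has no other vertex in $X$. We call $s$ its {\bf exit vertex}.

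Call a set $X\supseteq\{x,y\}$ {\bf tight} if it has exactly one port of each color. Then $|X|$ is odd and $G[X]$ has $k(|X|-1)/2+1$ edges, counting $e$. So a tight set shows that $\Gamma(G)>k$.

\section{Ear series}

In Sections 3--5 we assume that $G$ is not $k$-edge-colorable. We use this only through its consequence that the ends of the uncolored edge never miss a common color. In particular, if $\alpha$ is missing at $x$ and $\beta$ at $y$, then the $(\alpha,\beta)$-path from $x$ ends at $y$, since otherwise we could switch it. This path has an odd number of vertices, at least three. For a later count we need five.

\begin{LEM}\label{five}
Either $\Gamma(G)>k$, or we can choose $e$, a coloring $\varphi$, and colors $\alpha\in\phibar(x)$ and $\beta\in\phibar(y)$ so that the $(\alpha,\beta)$-path from $x$ to $y$ has at least five vertices.
\end{LEM}

\begin{proof}
Suppose that the path has vertex set $W=\{x,z,y\}$, so that with $e$ it forms a triangle. If $W$ is not tight, then some color $\delta\notin\{\alpha,\beta\}$ has a port of $W$ at each of the three vertices. Follow the $(\alpha,\delta)$-path from $x$ to its last vertex $s$ in $W$, and let $Q$ be the rest of the path, which starts with the $\delta$-port at $s$.

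Rename the vertices of $W$ so that $x=s$. Recolor the triangle by leaving $xy$ uncolored and giving $\beta$ to $xz$ and $\alpha$ to $yz$. The $\alpha$-stub at $x$ now forms an $(\alpha,\delta)$-path with $Q$; switch it. Then $x$ misses $\delta$, and the $(\delta,\beta)$-path from $x$ to $y$ runs along $xz$ and through the $\delta$-port at $z$. So it has a vertex outside $W$, and we take $\delta$ in place of $\alpha$.
\end{proof}

Assume the second outcome, and fix $e,\varphi,\alpha,\beta$. The {\bf ear series} $X_0,X_1,\dots$ is constructed under $\varphi$ as follows.

\medskip\noindent{\bf Algorithm 3.1}

\noindent{\bf Iteration 0.} Let $X_0=\{x,y\}$, $\delta_1=\beta$ and $s_1=y$. Let $X_1$ be the vertex set of the $(\alpha,\beta)$-path from $x$ to $y$.

\noindent{\bf Iteration $m$} $(m\ge1)$. If $X_m$ is tight, stop. Otherwise choose a color $\delta_{m+1}$ that occurs on more than one port of $X_m$.
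\begin{itemize}
\item If two $(\alpha,\delta_{m+1})$-paths meet $X_m$, stop. (We shall see that this does not happen.)
\item Otherwise let $s_{m+1}$ be the last vertex of $X_m$ on the $(\alpha,\delta_{m+1})$-path from $x$. Let $X_{m+1}$ consist of the vertices of this path from $x$ to $s_{m+1}$ and the vertices of all $(\alpha,\delta_{m+1})$-cycles that meet $X_m$.
\end{itemize}

By induction, for $m\ge1$ we have $X_{m-1}\subseteq X_m$ and

\medskip\noindent{\bf (3.1)} the only ports of $X_m$ colored $\alpha$ or $\delta_m$ are the $\alpha$-stub at $x$ and a $\delta_m$-port at $s_m$.

\medskip\noindent Hence $|X_m|$ is odd and $X_m\ne X_{m-1}$. So the algorithm stops, and $|X_m|\ge2m+3$ for $m\ge1$. Every vertex of $X_m-X_{m-1}$ is an inner vertex of an {\bf ear}: a segment $u_0u_1\dots u_l$ in $X_m$, colored alternately $\alpha$ and $\delta_m$, of which exactly the ends $u_0,u_l$ lie in $X_{m-1}$. For $m\ge2$ the first and last edges of an ear have color $\delta_m$.

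\begin{DEF}
Let $K_m$ be the set of edges that, for some $1\le i\le m$, have both ends in $X_i$ and are colored $\alpha$ or $\delta_i$ by $\varphi$. Let $\CC_m$ be the set of all colorings that agree with $\varphi$ on $K_m$ and in which $x$ misses $\alpha$ and $y$ misses $\beta$.
\end{DEF}

Thus $\CC_0\supseteq\CC_1\supseteq\cdots$, and (3.1) holds under every coloring in $\CC_m$. Whenever $X_m$ is elementary under such a coloring, each of its vertices misses a color other than $\alpha$ and $\beta$.

\begin{DEF}
Let $m\ge1$ and $\psi\in\CC_m$. At level $m$, the colors $\alpha,\delta_1,\dots,\delta_m$ are {\bf rigid} and the others are {\bf free}. A free color is {\bf spare} if it is missing at a vertex of $S_m$, where $S_1=X_0$ and $S_m=X_{m-1}-\{s_m\}$ for $m\ge2$. At level $0$ all colors are free and none is spare.
\end{DEF}

\begin{LEM}\label{count}
Let $X_m$ be elementary under $\psi\in\CC_m$, and let $d$ be the number of rigid colors not in $\psibar(X_m)$. Then $\psibar(X_m)$ contains at least $2d+3$ free colors. If $m\ge1$, it contains at least $2d+2$ spare colors.
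\end{LEM}

\begin{proof}
If $m=0$, then $d=0$ and $|\psibar(X_0)|\ge4$. Let $m\ge1$, and let $q$ be the number of rigid colors in $\psibar(X_m)-\{\alpha,\beta\}$. Then $d+q\le m-1$. As $|S_m|\ge2m$, there are at least $2m-q\ge2d+2$ spare colors. As $|X_m|\ge2m+3$, at least $2m+3-q\ge2d+3$ free colors are missing at $X_m$.
\end{proof}

\begin{DEF}
Let $X_m$ be elementary under $\psi\in\CC_m$. A {\bf guard system} assigns to each rigid color two spare colors, its {\bf guards}. The rigid colors in $\psibar(X_m)$ all receive one {\bf common pair}. The pairs of the other rigid colors are disjoint from it and from each other. For $W\supseteq X_m$, the set of {\bf usable} colors is
\[
U(W)=\psibar(W)-\{\text{guards of the rigid colors not in }\psibar(W)\}.
\]
A {\bf guarded tree} is a sequence $T=(f_1,w_1,\dots,f_p,w_p)$, $p\ge0$, with the following property. Put $W_i=X_m\cup\{w_1,\dots,w_i\}$. Then each $f_i$ is an edge joining $W_{i-1}$ to a vertex $w_i\notin W_{i-1}$, and $\psi(f_i)\in U(W_{i-1})$. The vertex set of $T$ is $W_p$.
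\end{DEF}

By Lemma~\ref{count} a guard system exists. It can be chosen so that any two given colors of $\psibar(X_m)$ lie in $U(X_m)$: put those that are spare into the common pair. The set $U(W)$ grows with $W$, and it contains $\alpha$ and all of $\psibar(W)-\psibar(X_m)$. Moreover,

\medskip\noindent{\bf (3.2)} $U(W)$ contains either all or none of a rigid color and its two guards.

\medskip The induction is carried by the following statement.

\begin{THM}\label{tech}
Let $X_m$ be a member of the ear series and let $\psi\in\CC_m$. The following hold under $\psi$.
\begin{description}
\item[A1:] $X_m$ is elementary.
\item[A2:] If $\gamma$ is spare and $\eta\ne\gamma$, then a $(\gamma,\eta)$-path that does not contain the $\gamma$-stub at $X_{m-1}$ has no vertex in $X_{m-1}$ and no edge in $K_m$.
\item[A3:] For every guard system, every guarded tree has an elementary vertex set.
\item[A4:] Let $\gamma\in\psibar(X_m)$ and $\delta\in[k]$. Suppose that either $\delta\in\psibar(X_m)$, or for some $\pi\in\{\alpha,\gamma\}$ there is a $(\pi,\delta)$-exit path of $X_m$ whose exit vertex misses a color $\sigma\notin\{\alpha,\beta,\gamma\}$. Then some set $Y\supseteq X_m$ has at most one port with a color in $\{\alpha,\gamma,\delta\}$, apart from the stubs at $X_m$ colored $\alpha$ or $\gamma$.
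\item[A5:] If $\gamma\in\psibar(X_m)$ and $\eta\ne\gamma$, then only one $(\gamma,\eta)$-path meets $X_m$.
\end{description}
\end{THM}

We first deduce Conjecture~\ref{GS}.

\begin{THM}\label{con}
If $\chi'(G)\ge\D(G)+2$, then $\chi'(G)=\Gamma(G)$.
\end{THM}

\begin{proof}
Let $k=\chi'(G)-1$. It suffices to show that $\Gamma(G)>k$. Passing to a minimal subgraph that is not $k$-edge-colorable, we are in the setting above. By Lemma~\ref{five} we may run Algorithm~3.1, and by (A5) it can stop only at a tight set.
\end{proof}

\section{Proof of Theorem~\ref{tech}}

We use induction on $m$, and at each level prove (A1)--(A5) in this order, each for all colorings in $\CC_m$. At level $0$, (A1) is our standing assumption and (A2) is vacuous. The step from (A1) and (A2) to (A3) is Lemma~\ref{LA3} in the next section. The other four steps follow.

\begin{LEM}[A4]\label{LA4}
At level $m$, (A1) and (A3) imply (A4).
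\end{LEM}

\begin{proof}
Write $X=X_m$. Let $F$ be the set of elements colored $\alpha$, $\gamma$ or $\delta$, except for the stubs at $X$ colored $\alpha$ or $\gamma$. The set $F$ stays fixed while we change the coloring. We seek a set $Y\supseteq X$ with at most one port in $F$.

Any guarded tree can be extended until no edge leaving its vertex set $Y$ has a color in $U(Y)$. Call the result a {\bf closure}. By (A3),

\smallskip (1) the vertex set $Y$ of a closure has exactly one port of each color in $U(Y)$, and this port is a stub.

\smallskip If $\delta\in\psibar(X)$, choose guards with $\gamma,\delta\in U(X)$; a closure of the empty tree then gives $Y$. Otherwise choose guards with $\gamma,\sigma\in U(X)$. We proceed in rounds, updating a coloring $\psi\in\CC_m$, a guarded tree $T$ with vertex set $W$, a color $\delta\notin\psibar(W)$, and a $(\pi,\delta)$-exit path $Q$ of $W$, so that

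\smallskip (2) $\pi\in U(X)$, $F$ contains no stub at $W$, and $\psi(F)\subseteq U(W)\cup\{\delta\}$;

(3) after the first round, every element of $F$ colored $\delta$ lies on $Q$.

\smallskip\noindent Initially $T$ is empty and $Q$ is the given exit path.

To perform a round, take a closure of $T$, with vertex set $Y$. By (1) and (2), every port of $Y$ in $F$ has color $\delta$. We are done unless there are at least two. In that case $\delta\notin\psibar(Y)$ by (1), so $F$ contains no stub at $Y$. Let $s$ be the last vertex of $Q$ in $Y$, and let $Q'$ be the part of $Q$ from $s$ on. By (1), $Q'$ starts with an edge colored $\delta$.

In any round but the first, $Q$ contains two ports of $Y$ by (3), and so $s\notin W$. If $s\notin W$, let $\sigma$ be any color missing at $s$. If $s\in W$, we are in the first round and keep the given $\sigma$. In both cases $\sigma\in\psibar(s)\cap U(Y)$, $\sigma\ne\pi$ and $\sigma\notin\psi(F)$; in the former case this uses (2) and the fact that $Y$ is elementary. No edge leaving $Y$ has color $\pi$ or $\sigma$. Recolor in three steps.
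\begin{itemize}
\item[(i)] Interchange $\pi$ and $\sigma$ on the elements with no end in $Y$.
\item[(ii)] The $\sigma$-stub at $s$ now forms a $(\sigma,\delta)$-path with $Q'$. Switch it.
\item[(iii)] The first edge of $Q'$ is now the only edge leaving $Y$ colored $\pi$ or $\sigma$, so it starts a $(\pi,\sigma)$-exit path $Q''$ of $Y$. Interchange $\pi$ and $\sigma$ on the elements that have no end in $Y$ and are not on $Q''$.
\end{itemize}
After (i) and (ii), no element of $F$ without an end in $Y$ has color $\pi$. So after (iii), every element of $F$ colored $\sigma$ lies on $Q''$. No edge inside $Y$ has changed. The only stub at $Y$ that has changed is at $s$, from $\sigma$ to $\delta$. Hence the new coloring is in $\CC_m$.

If $s\notin W$, replace $T$ by the initial segment of the closure that ends at $s$. This is still a guarded tree. If $s\in W=X$, keep $T$ empty and choose new guards with $\gamma,\delta\in U(X)$. In both cases (2) and (3) hold with $\sigma$ and $Q''$ in place of $\delta$ and $Q$. Every round after the first enlarges $W$, so the process ends with the required set $Y$.
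\end{proof}

\begin{LEM}[A5]\label{LA5}
At level $m$, (A1) and (A4) imply (A5).
\end{LEM}

\begin{proof}
One $(\gamma,\eta)$-path contains the $\gamma$-stub at $X_m$. Suppose that another one, $P$, meets $X_m$. If $\eta\notin\psibar(X_m)$, then both stubs of $P$ are outside $X_m$, so $P$ contains an exit path whose exit vertex does not miss $\gamma$. Thus (A4) applies with $\delta=\eta$, whether or not $\eta\in\psibar(X_m)$. It gives a set $Y$ with at most three ports colored $\gamma$ or $\eta$. But the two paths contain four.
\end{proof}

\begin{LEM}[A1]\label{LA1}
(A1) and (A5) at level $m$ imply (A1) at level $m+1$.
\end{LEM}

\begin{proof}
Let $\psi\in\CC_{m+1}$ and $\delta=\delta_{m+1}$, and choose $\gamma\in\psibar(X_m)-\{\alpha,\delta\}$. For $\eta\notin\{\alpha,\delta,\gamma\}$, call a $(\gamma,\eta)$-path \emph{outer} if it does not contain the $\gamma$-stub at $X_m$. By (A5) an outer path avoids $X_m$, so switching it keeps the coloring in $\CC_{m+1}$.

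Suppose that two stubs at $X_{m+1}$ have the same color $\eta$. One of them is at an inner vertex of an ear, so $\eta\notin\{\alpha,\delta\}$. If $\eta\ne\gamma$, one of the two stubs lies on an outer path, which we switch. Hence we may assume that an inner vertex $u_j$ of an ear $u_0\dots u_l$ misses $\gamma$. Make $j$ as small as possible by switching outer paths.

Now choose a color $\eta\notin\{\alpha,\delta\}$ missing at $u_{j-1}$, with $\eta\ne\beta$ if $j=1$. This is possible for $j=1$ because $u_0$ misses a color other than $\alpha,\beta$, and either $\delta=\beta$ or $u_0u_1$ has color $\delta$. Suppose that $\eta\ne\gamma$. The $(\gamma,\eta)$-path at $u_{j-1}$ is not outer, by (A5) if $j=1$ and by minimality if $j>1$. So the $(\gamma,\eta)$-path at $u_j$ is outer, and we switch it.

In either case $u_{j-1}$ and $u_j$ now both miss $\eta$. Switch the path formed by their $\eta$-stubs and the ear edge $u_{j-1}u_j$. The new coloring is in $\CC_m$, and each of the two remaining parts of the ear ends in a new stub colored $\alpha$ or $\delta$. Counting the $\alpha$-stub at $x$, three stubs lie on $(\alpha,\delta)$-paths that meet $X_m$. This contradicts (A5).
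\end{proof}

\begin{LEM}[A2]\label{LA2}
(A1), (A4) and (A5) at level $m$ imply (A2) at level $m+1$.
\end{LEM}

\begin{proof}
Let $\psi\in\CC_{m+1}$ and $\delta=\delta_{m+1}$. Let $\gamma$ be spare at level $m+1$, and let $P$ be a $(\gamma,\eta)$-path that does not contain the $\gamma$-stub at $X_m$. By (A5), $P$ avoids $X_m$ and hence $K_m$. Suppose that $P$ has an edge in $K_{m+1}$. Then $\eta\in\{\alpha,\delta\}$ and $P$ meets $X_{m+1}$.

If $\delta\notin\psibar(X_m)$, then $m\ge1$, and by (3.1) the $\delta$-port at $s_{m+1}$ starts an $(\alpha,\delta)$-exit path of $X_m$. Its exit vertex $s_{m+1}$ does not miss $\gamma$, because $\gamma$ is spare. So (A4) applies in any case, and gives a set $Y$. An ear with a vertex outside $Y$ would contain two edges leaving $Y$. Hence $X_{m+1}\subseteq Y$. Now two $(\gamma,\eta)$-paths meet $Y$ and contain four of its ports, contrary to (A4).
\end{proof}

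\section{Elementariness}

\begin{LEM}[A3]\label{LA3}
At level $m$, (A1) and (A2) imply (A3).
\end{LEM}

Fix the guard system and the colors of the stubs at $X_m$. The {\bf path number} of a guarded tree $T=(f_1,w_1,\dots,f_p,w_p)$ is the least $j\ge0$ such that $f_{i+1}$ is incident with $w_i$ whenever $j<i<p$. Let $T_i$ be the initial segment of $T$ with $i$ edges. Its path number is at most $j$.

Suppose that the lemma fails. Choose $\psi\in\CC_m$ and a guarded tree $T$ whose vertex set is not elementary, with $(j,p)$ lexicographically minimum. Then $p\ge1$, $j<p$, and $W_{p-1}$ is elementary. The last vertex $t=w_p$ misses a color of $\psibar(W_{p-1})$. For $i<p$ put
\[
U_i=U(W_i),\qquad L_i=U_i-\{\psi(f_1),\dots,\psi(f_i)\}.
\]
We have $L_0=U_0$, and $U_i-U_{i-1}\subseteq L_i$ for $i\ge1$. A color missing at $w_i$ lies in $U_i-U_{i-1}$, and if it is rigid then so do its guards, by (3.2). With Lemma~\ref{count} this gives

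\medskip\noindent{\bf (5.1)} $U_i$ contains at least $i+3$ free colors.

\subsection{Changing the color missing at the last vertex}

Call a pair of colors {\bf safe} if both are free or one is spare.

\begin{CLA}\label{move}
Let $i<p$, and let $\theta,\theta'\in\psibar(W_i)$ be a safe pair of colors, neither of which is on $f_1,\dots,f_i$. If $t$ misses $\theta$, then the $(\theta,\theta')$-path at $t$ has no stub at $W_{p-1}$, and switching it gives a coloring in $\CC_m$.
\end{CLA}

\begin{proof}
There is just one stub of each of the two colors at $W_{p-1}$. It suffices to show that these two stubs are the ends of one path. The path at $t$ is then a different one, and switching it preserves $\CC_m$, by (A2) or because both colors are free.

Suppose that they lie on different paths, and let $h\le i$ be least such that both are at $W_h$. If $h>0$, select one that is at $w_h$. If $h=0$, select either, but so that the other has a spare color if this is possible. Switch the path of the selected stub. This changes no other stub at $W_{p-1}$ and none of $f_1,\dots,f_h$, and $W_h$ is no longer elementary. If $m=h=0$, then $x$ and $y$ miss a common color, which is impossible. Otherwise the new coloring is in $\CC_m$, again by (A2) or because both colors are free. It contradicts (A1) if $h=0$, and makes $T_h$ a smaller counterexample if $h>0$.
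\end{proof}

We call the switch at $t$ in Claim~\ref{move} the {\bf move} $\theta\to\theta'$; the move $\theta\to\theta$ does nothing. After the move, $t$ misses $\theta'$. If $\theta,\theta'\in L_i$, then $f_1,\dots,f_i$ keep their colors and any later edge of $T$ that changes receives a color in $U_i$. So $T$ remains a minimum counterexample.

\begin{CLA}\label{start}
We may assume that $t$ misses a free color of $L_h$ for some $h<p$.
\end{CLA}

\begin{proof}
Let $\theta\in\psibar(t)\cap\psibar(W_{p-1})$. If $\theta\notin U_{p-1}$, then $\theta$ is a guard and is on no edge of $T$. By (5.1) some free $\theta'\in U_{p-1}$ is on no edge of $T$ either. The move $\theta\to\theta'$ changes no edge of $T$ and proves the claim. Otherwise let $h$ be least with $\theta\in U_h$, so that $\theta\in L_h$. If $\theta$ is rigid, its guards are in $L_h$ by (3.2), and we move to one of them.
\end{proof}

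\begin{CLA}\label{trunk}
If $j\ge1$ and $t$ misses a free color of $L_h$ with $h\le j$, then we may assume that $t$ misses a free color of $U_{j-1}$ that is on none of $f_1,\dots,f_{j+1}$.
\end{CLA}

\begin{proof}
By (5.1), $U_{j-1}$ has at least $j+2$ free colors. If $h=j$, first move to one that lies in $L_j$. In any case $t$ now misses a free color $\theta\in U_{j-1}$. Choose a free $\theta'\in U_{j-1}$ that is on none of $f_1,\dots,f_{j+1}$. We may assume that $\theta'\ne\theta$. Let $P$ be the $(\theta,\theta')$-path at $t$.

Suppose that $P$ meets $W_j$, and follow it from $t$ to its first vertex $u$ in $W_j$. Append the segment from $u$ to $t$ to $T_j$ if $u=w_j$, and to $T_{j-1}$ otherwise. The result is a guarded tree with path number less than $j$. Its vertex set is not elementary, since $t$ misses $\theta\in\psibar(W_{j-1})$. This contradicts minimality.

So $P$ avoids $W_j$. It therefore contains none of $f_1,\dots,f_{j+1}$ and no stub at $W_{p-1}$. Its colors are free and lie in $U_{j-1}$, so switching it proves the claim.
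\end{proof}

\begin{CLA}\label{end}
We may assume that $t$ misses a free color of $L_{p-1}$.
\end{CLA}

\begin{proof}
By Claim~\ref{start}, $t$ misses a free color $\theta\in L_i$ for some $i$. We show that $i$ can be increased if $i<p-1$. If $j\ge1$ and $i\le j$, this follows from Claim~\ref{trunk}. So let $i>j$ or $i=0$. We may assume that $\psi(f_{i+1})=\theta$, as otherwise $\theta\in L_{i+1}$. Let $u$ be the end of $f_{i+1}$ in $W_i$; thus $u=w_i$ if $i>0$.

Suppose first that $u$ misses a color $\eta\in L_i$, as it does when $i>0$. If $\eta$ is free, move $\theta\to\eta$. Since $u$ still misses $\eta$, we have $\eta\in L_{i+1}$. If $\eta$ is rigid, its guards are in $L_i$. Make the moves $\theta\to g\to\eta$, where $g$ is one of them. Then move from $\eta$ to a guard of $\eta$ that is not now on $f_{i+1}$. This last move does not change $f_{i+1}$, so that guard lies in $L_{i+1}$.

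In the remaining case $i=0$ and $u$ misses a guard, so $m\ge1$ and $u\in X_{m-1}$. Move $\theta\to g$, where $g\ne\theta$ belongs to the common pair. By (A2) the switched path avoids $u$. So $f_1$ keeps the color $\theta$, and $g\in L_1$.
\end{proof}

\subsection{Case verification}

Let $t$ miss a free color $\theta\in L_{p-1}$, and let $u$ be the end of $f_p$ in $W_{p-1}$.

\medskip\noindent{\bf Case 1:} $p>j+1$ or $p=1$.

Here $u=w_{p-1}$ or $u\in X_m$, respectively. Choose $\eta\in\psibar(u)-\{\alpha,\beta\}$. It is on none of $f_1,\dots,f_{p-1}$. By Claim~\ref{move} we can make $t$ miss $\eta$, moving first to a guard of $\eta$ if $\eta$ is rigid. The color $c$ of $f_p$ is then missing at a vertex of $W_{p-1}$ other than $u$. Switch the path formed by $f_p$ and the $\eta$-stubs at its ends. The new coloring is in $\CC_m$, and $u$ also misses $c$. This contradicts (A1) if $p=1$, and otherwise makes $T_{p-1}$ a smaller counterexample.

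\medskip\noindent{\bf Case 2:} $p=j+1\ge2$.

Here $u\in W_{j-1}$, by the definition of $j$. It suffices to arrange that $\psi(f_p)\in U_{j-1}$ and that $t$ misses a color of $U_{j-1}$. Indeed, $(T_{j-1},f_p,t)$ is then a counterexample with smaller path number.

By (5.1), $U_{j-1}\cap L_j$ contains two free colors. After a move we may assume that $\theta$ is one of them; let $\theta'$ be the other. Let $c=\psi(f_p)$. We are done unless $c\in U_j-U_{j-1}\subseteq L_j$.

If $c$ is free, the move $\theta\to c$ gives $f_p$ the color $\theta$. The move $c\to\theta'$ then leaves $f_p$ unchanged, and we are done. If $c$ is rigid, its guards $g,g'$ lie in $U_j-U_{j-1}$. Make the moves
\[
\theta\to g\to c\to g'\to\theta .
\]
The second gives $f_p$ the free color $g$, and the others leave $f_p$ unchanged. We are now in the situation just treated.

This proves Lemma~\ref{LA3}, and with it Theorem~\ref{tech}. \qed

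\section{Conclusion}

It remains to read the argument as an algorithm. Let $n=|V|$.

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that we are given $k\ge\D(G)+1$ and a $k$-edge-coloring of $G-e$, with no assumption on $\chi'(G)$. We show how to find a $k$-edge-coloring of $G$ or a tight set. If at any time the ends of the uncolored edge miss a common color, we color that edge and finish. Carry out the proof of Lemma~\ref{five}, and then Algorithm~3.1. Unless we finish or find a tight set, we obtain two paths that contradict (A5).

A \emph{violation} is a coloring in some $\CC_m$ together with an explicit counterexample to (A1), (A2), (A3) or (A5) at level $m$: two stubs, a path, a guarded tree with its guard system, or two paths, respectively. Order the statements as they were proved. Given a violation of one of them, follow its proof. Whenever that proof uses an earlier statement other than (A4), test the statement on the coloring and the set, path or tree at hand. Whenever it uses (A4), run the construction of Lemma~\ref{LA4} with the same tests. Since the proof ends in a contradiction, either we finish or some test fails. A failed test is a violation of an earlier statement, and we discard the old violation and continue with the new one. A violation of (A1) at level $0$ allows us to color the edge. Thus we never backtrack, and we handle $O(n)$ violations in all.

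Count as one step a switch, an interchange outside a set, a test, a choice of colors or guards, or the addition of an edge to a tree. Each step takes $O(nk)$ time. Lemma~\ref{LA4} has $O(n)$ rounds of $O(n)$ steps, and Lemmas~\ref{LA5} and~\ref{LA2} each call it at most once. The minimal choices in the other two proofs become loops. In Lemma~\ref{LA1} we lower $j$ by a switch as long as the path at $u_{j-1}$ is outer, which takes $O(n)$ steps. In Section~5 we truncate the tree to its shortest non-elementary initial segment. Then $O(n)$ steps produce an earlier violation or an explicit counterexample with smaller $(j,p)$, with which we start again. There are at most $n^2$ pairs $(j,p)$. So each violation costs $O(n^3)$ steps, and the whole procedure takes $O(n^5k)$ time.

To color a multigraph $G$, start with $k=\D(G)+1$ and insert the edges one at a time, applying the procedure to the subgraph formed so far. If it returns a tight set, then $\Gamma(G)\ge k+1$. In that case we keep the previous coloring, increase $k$ by one, and give the new edge the new color. At all times $k\le\max\{\D(G)+1,\Gamma(G)\}$. Greedy coloring shows that $\Gamma(G)\le\chi'(G)\le2\D(G)$, so the total time is $O(|E|\,n^5\D(G))$. The second sentence of the theorem follows from $\chi'(G)\ge\Gamma(G)$.
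\end{proof}

We have not tried to optimize the running time.

\end{document}
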